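\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{rw}{Related works and motivations}
\newtheorem*{str}{Strategy of the proofs}
\newtheorem*{plan}{Plan of the paper}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\YY}{\mathcal Y}
\newcommand{\Se}{\mathbb S}
\newcommand{\Db}{\mathrm D^b}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bj}{\mathbf j}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
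\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Gepner stability conditions and a bound for graded matrix factorizations independent of the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in characteristic $p$ the size of a reduced graded matrix factorization is at least exponential in the codimension of the singular locus, with a base depending only on $p$, and not on the degree or the weights. For rigid factorizations of isolated singularities we obtain such a bound in every characteristic. Both results rest on an inequality for the homology of tensor products of two-periodic complexes, which we prove using Serre-invariant stability conditions for Fermat polynomials.
\end{abstract}

\section{Introduction}

Let $k$ be a field and let $W$ be a nonzero weighted homogeneous polynomial in $S=k[x_1,\dots,x_n]$, where the variables have positive weights. A matrix factorization of $W$ of size $r\ge1$ is a pair of $r\times r$ matrices over $S$ whose product is $W\cdot\mathrm{id}$. It is \emph{reduced} if all the entries vanish at the origin. Eisenbud \cite{Eis} identified reduced graded matrix factorizations with graded maximal Cohen--Macaulay modules over $S/(W)$ without free summands, the size being the number of generators. For a smooth projective hypersurface these are the arithmetically Cohen--Macaulay (ACM) bundles with no summand $\mathcal O(j)$.

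Let $c$ be the height of the ideal $(W,\partial_1W,\dots,\partial_nW)$, so that $c=n$ for an isolated singularity. A conjecture of Buchweitz, Greuel and Schreyer \cite{BGS} predicts that
\[
r\ge 2^{\lfloor (c-1)/2\rfloor};
\]
see \cite{Erm, BW} for the graded formulation. The predicted bound is exponential in $c$ and does not involve the degree of $W$. We prove a bound with these two features in positive characteristic.

\begin{thm}[Theorem \ref{thm_charp}]\label{thm_main}
Assume that $k$ has characteristic $p>0$. The size $r$ of a reduced graded matrix factorization of $W$ satisfies
\[
2r\ge 2^{c/(158p)}.
\]
If $p=2$, then $2r\ge 2^{c/150}$.
\end{thm}

In characteristic zero we need an assumption on the factorization. We call it \emph{rigid} if the associated module $M$ has $\Ext^1_{S/(W)}(M,M)=0$ in all internal degrees.

\begin{thm}[Section \ref{sec_rigid}]\label{thm_rigid}
Let $k$ be any field and assume $c=n$. The size $r$ of a rigid reduced graded matrix factorization of $W$ satisfies $2r\ge 2^{n/150}$.
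\end{thm}

These statements fall short of the full conjecture. The base is smaller than $\sqrt2$, the factorizations are graded, and in characteristic zero we only treat the rigid ones.

The main point is the following inequality for factorizations of $0$, that is, two-periodic complexes of free modules. Here $S$ has the standard grading, $\rk$ is the total rank and $h$ is the total dimension of the homology. We say that a graded factorization of $0$ of degree $d\geq1$ is \emph{of Jacobian type} if the members of some regular sequence of $n$ forms of degree $d$ act on it by null-homotopic maps.

\begin{thm}[Sections \ref{sec_proof}--\ref{sec_end}]\label{thm_tensor}
Let $k$ be any field and let $X$, $G$ be graded factorizations of $0$ of the same degree, with $G$ of Jacobian type. Then
\[
h(X\otimes G)\le (4\pi^2)^n\,\rk(X)\,h(G).
\]
\end{thm}

An exponential factor cannot be avoided, see Example \ref{ex}.

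\begin{rw}
The classical lower bounds that hold for every $W$ and every factorization come from heights of determinantal ideals and are linear in $c$ \cite{Bru, BGS}. Erman \cite{Erm} proved the conjecture for generic polynomials of given degree and strength. See \cite{LRT} for a linear bound for Ulrich bundles, and \cite{BW} for consequences of the conjecture for sheaf cohomology.

Walker \cite{Wal} bounded the rank of a free resolution by estimating the homology of its tensor square from both sides. VandeBogert \cite{Van} did the same in characteristic $2$ for differential modules with a free flag in the sense of \cite{ABI}, obtaining the lower estimate from the Tate construction. We follow this scheme. When $X$ has a flag, the upper estimate $h(X\otimes G)\le\rk(X)h(G)$ is immediate. The complexes coming from matrix factorizations need not have a flag, and without one that estimate is false. Theorem \ref{thm_tensor} is its replacement.

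Stability conditions on which the grading shift, and hence the Serre functor, acts by a rotation were introduced by Toda \cite{Tod} and are said to be of Gepner type. Over $\mathbb C$ they were recently constructed for all smooth hypersurfaces by Aravena, Liu and Tevelev \cite{ALT}; see also \cite{Wu}. In \cite{ALT} the Fermat case is obtained from iterated products with a quiver of type $A$, followed by descent along a finite group, and a mass--Hom bound in the sense of \cite{HLR} is proved. Sections \ref{sec_product} and \ref{sec_fermat} have the same outline. We include a full proof because we need positive characteristic and an explicit constant, uniform in the degree.
\end{rw}

\begin{str}
Multiplying one of the two maps of $X$ by a parameter $\beta$ degenerates $X$ to a complex with a flag. To get information on $X\otimes G$ we have to rescale $G$ in the same way, and then the homology of $G$ jumps at $\beta=0$. We therefore tensor $G$ with a factorization of a Fermat polynomial whose degree is slightly smaller than that of $G$. The special fibre then lies in a category with a Gepner stability condition, and a variant of Langton's algorithm replaces it by one whose mass is controlled by $h(G)$. The mass--Hom bound turns this into Theorem \ref{thm_tensor}.

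For Theorem \ref{thm_main} we take for $G$ the endomorphism complex of the factorization. If $q$ is a power of $p$, the Tate construction gives $h(G^{\otimes q})\ge q^nh(G)$. This beats the factor $(4\pi^2)^n$ as soon as $q\ge40$. For Theorem \ref{thm_rigid} we use cyclic Adams operations instead.
\end{str}

\begin{plan}
Section \ref{sec_prelim} fixes the notation and collects some elementary lemmas. In Section \ref{sec_gepner} we construct the stability conditions and prove Theorem \ref{thm_tensor}. Theorems \ref{thm_main} and \ref{thm_rigid} are deduced in Section \ref{sec_bounds}.
\end{plan}

\section{Preliminaries on stability conditions and matrix factorizations}\label{sec_prelim}

None of our statements is affected by a field extension, so we take $k$ algebraically closed. Unless we say otherwise, $S$ has the standard grading, and $\mm=(x_1,\dots,x_n)$.

\subsection{Stability conditions and mass}

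We use stability conditions $\sigma=(Z,\PP)$ in the sense of \cite{Bri07}. For an interval $I$, we write $\PP(I)$ for the category of objects whose Harder--Narasimhan (HN) factors have phases in $I$. The \emph{mass} $m_\sigma(E)$ is the sum of the numbers $|Z(E_i)|$ over the HN factors $E_i$ of $E$. By \cite[Proposition 3.3]{Ike}, every distinguished triangle $E'\to E\to E''$ gives
\begin{equation}\label{eq_triangle}
m_\sigma(E)\le m_\sigma(E')+m_\sigma(E'').
\end{equation}
When the Grothendieck group $K_0$ has finite rank, the \emph{support property} means that $\|[E]\|\le C|Z(E)|$ for all semistable $E$, for some norm on $K_0\otimes\mathbb R$ and some constant $C$. We denote by $\mathrm{dist}(\sigma,\tau)$ Bridgeland's distance between the slicings of $\sigma$ and $\tau$.

\begin{thm}[{\cite[Lemma 6.4, Theorem 7.1]{Bri07}}, see also {\cite[Appendix B]{BM}}]\label{thm_bridgeland}
\leavevmode
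\begin{enumerate}
\item If $\sigma$ and $\tau$ have the same central charge and $\mathrm{dist}(\sigma,\tau)<1$, then $\sigma=\tau$.
\item Let $\sigma=(Z,\PP)$ have the support property and let $0<\epsilon<\frac18$. Let $Z'$ be a homomorphism with $|Z'(E)-Z(E)|<\sin(\pi\epsilon)|Z(E)|$ for all $\sigma$-semistable $E$. Then $Z'$ is the central charge of a stability condition $\sigma'$ with $\mathrm{dist}(\sigma,\sigma')<\epsilon$.
\end{enumerate}
\end{thm}

\subsection{Matrix factorizations}

A \emph{factorization} of $W\in S$, where $W=0$ is allowed, is a $\Z/2$-graded free module $E=E_0\oplus E_1$ of finite rank with an odd endomorphism $\delta$ such that $\delta^2=W$. We write $\delta_1\colon E_1\to E_0$ and $\delta_0\colon E_0\to E_1$ for its components, and $\rk E=\rk E_0+\rk E_1$. It is \emph{graded of degree $d$} if $E_0$, $E_1$ are graded, $\delta_1$ has degree $0$ and $\delta_0$ has degree $d$. The homotopy category of graded factorizations of $W$ is triangulated, and the grading shift satisfies $(d)=[2]$.

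The dual $E^\vee$ is a factorization of $-W$, and $E\otimes E'$ is a factorization of $W+W'$. If $E$, $E'$ are graded of degree $d$, then so is $E\otimes E'$, with even part $(E_0\otimes E_0')\oplus(E_1\otimes E_1')(d)$. For a $\Z/2$-graded complex $G$ we set
\[
h(G)=\dim_kH_0(G)+\dim_kH_1(G),\qquad \chi(G)=\dim_kH_0(G)-\dim_kH_1(G).
\]
If $G$ is of Jacobian type, then $h(G)<\infty$, and $X\otimes G$ is of Jacobian type for every graded factorization $X$ of $0$ of the same degree.

\begin{lemma}\label{lem_koszul}
Let $Y$ be of Jacobian type and degree $d$, and let $1\le \ell_1,\dots,\ell_n\le d$. Then
\[
h\big(Y/(x_1^{\ell_1},\dots,x_n^{\ell_n})Y\big)\ge \frac{\ell_1\cdots\ell_n}{(4d)^n}\,h(Y).
\]
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_n$ be a regular sequence of forms of degree $d$ which are null-homotopic on $Y$. The natural map from $Y$ to its tensor product with the Koszul complex on the $f_i$ is split injective. Hence $H(Y)\to H(Y/(f)Y)$ is injective. For $I=(x_1^d,\dots,x_n^d)$ we have $I^n\subset\mm^{nd}\subset(f)$, so $H(Y)\to H(Y/I^nY)$ is injective too. As $S/I^n$ is filtered by $\binom{2n-1}{n}\le4^n$ copies of $S/I$, we get $h(Y)\le4^nh(Y/IY)$.

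We now lower the exponents one at a time. Let $Y'$ be a quotient of $Y$ by powers of the variables other than $x_i$. Then $h(Y'/x_i^\ell Y')=2\sum_b\min(\ell,b)$, where $b$ runs over the sizes of the Jordan blocks of $x_i$ on $H(Y')$. Since $\min(\ell,b)\ge\frac{\ell}{d}\min(d,b)$ for $\ell\le d$, the lemma follows.
\end{proof}

\subsection{Factorizations of $x^D$}\label{sec_one}

Fix $D\ge3$ and let $\TT_1$ be the homotopy category of graded factorizations of $x^D\in k[x]$. It is the stable category of graded $k[x]/(x^D)$-modules, and the derived category of a quiver of type $A_{D-1}$. We recall its standard description, see \cite{Tak, KST}.

The indecomposable objects are the factorizations $M_{a,b}$ with $\delta_1=x^{b-a}\colon k[x](-b)\to k[x](-a)$, for $a<b<a+D$. We have
\[
M_{a,b}(1)=M_{a-1,b-1},\qquad M_{a,b}[1]=M_{b-D,a},
\]
and the Serre functor is $\Se=(-1)[1]$. The Euler pairing $\chi(M_{a,b},M_{v,v+1})$ equals $1$ if $a\equiv v$, equals $-1$ if $b\equiv v$ modulo $D$, and vanishes otherwise. Set
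\[
\theta(M_{a,b})=\frac{D-1-2(a+b)}{2D},\qquad z(M_{a,b})=\frac{\sin(\pi(b-a)/D)}{\sin(\pi/D)}\,e^{i\pi\theta(M_{a,b})}.
\]
The function $z$ is additive, being a constant multiple of $e^{-2\pi ia/D}-e^{-2\pi ib/D}$, and irreducible morphisms raise $\theta$ by $1/D$. So $z$ is the central charge of a stability condition for which every indecomposable $M$ is semistable of phase $\theta(M)$.

For each real $t$, the objects with phases in $(t,t+1]$ form the category of representations of an alternating quiver of type $A_{D-1}$, whose derived category is $\TT_1$. The indecomposable projectives are the indecomposables of the two lowest phases, and their images under $\Se$ are the injectives. We denote by $\HH=\mathrm{mod}\,\Lambda$ the heart obtained for $t=-\frac12$. Its indecomposables are the $M_{a,b}$ with $0\le a+b\le D-1$, and they satisfy
\[
|\theta|\le\tfrac12-\eta,\qquad\text{where }\eta:=\tfrac1{2D}.
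\]
For $1\le j\le D-1$, let $P_j$ be the projective $M_{a,b}$ with $b-a=j$ and $a+b\in\{D-2,D-1\}$, and let $L_j$ be its simple quotient in $\HH$.

\begin{lemma}\label{lem_weights}
We have $\re z=\sum_jw_j\,\chi(P_j,-)$, or equivalently $\re z(L_j)=w_j$, where
\[
w_j=\frac{\sin(\pi j/D)}{2\cos(\pi/2D)}.
\]
\end{lemma}

\begin{proof}
We evaluate on the objects $M_{v,v+1}$ for $0\le v\le D-1$, which generate $K_0$. Note that $w_0=w_D=0$, and that $P_j=M_{a,b}$ has $0\le a<b\le D-1$. If $2v\le D-2$, the contributions come from $a=v$, that is, from $j=D-2-2v$ and $j=D-1-2v$. If $2v\ge D-1$, they come with a minus sign from $b=v$, that is, from $j=2v+2-D$ and $j=2v+1-D$. In both cases the sum is
\[
\frac{\sin(\pi(2v+2)/D)+\sin(\pi(2v+1)/D)}{2\cos(\pi/2D)}=\sin\frac{\pi(4v+3)}{2D}=\re z(M_{v,v+1}).\qedhere
\]
\end{proof}

\section{Gepner stability conditions and tensor products}\label{sec_gepner}

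Here we prove Theorem \ref{thm_tensor}. Section \ref{sec_product} contains the inductive step for the construction of stability conditions. The proof is laid out in Section \ref{sec_proof} and completed in Sections \ref{sec_fermat}, \ref{sec_langton} and \ref{sec_end}.

\subsection{Products with a quiver of type $A$}\label{sec_product}

Let $B$ be a finite dimensional algebra of finite global dimension, and let $\sigma=(Z,\PP)$ be a stability condition with the support property on $\CC=\Db(B)$. Put $\DD=\Db(B\otimes\Lambda)$, so that $K_0(\DD)=K_0(\CC)\otimes K_0(\TT_1)$. For $M\in\TT_1$ and $E\in\DD$, let $E_M=\RHom_\Lambda(M,E)\in\CC$. For $V\in\CC$ we have
\begin{equation}\label{eq_adj}
\Hom(V,E_M)=\Hom(V\boxtimes M,E),\qquad \Hom(E_M,V)=\Hom(E,V\boxtimes\Se M).
\end{equation}
We abbreviate $E_j=E_{P_j}$. Thus $E$ is a representation of the quiver with values in (the enhancement of) $\CC$, with $E_j$ at the vertex $j$. It is an iterated extension of the objects $E_j\boxtimes L_j$.

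For $s\in[0,1]$ put $z_s=\re z+is\im z$. For an indecomposable $M\in\HH$ define $\theta_s(M)=\frac1\pi\arg z_s(M)\in[-\frac12+\eta,\frac12-\eta]$, and extend this by $\theta_s(M[1])=\theta_s(M)+1$. The indecomposables of $\HH$ are still semistable with respect to $z_s$. For $s>0$, the condition $\theta(M)\in(0,1]$ implies $\theta_s(M)\in(0,1]$. We write
\[
Z_s=Z\otimes z_s=Z_0+isZ^{\mathrm{im}},\qquad Z^{\mathrm{im}}=Z\otimes\im z.
\]

\begin{dfn}
A stability condition on $\DD$ is \emph{$s$-adapted} if its central charge is $Z_s$, and $V\boxtimes M$ is semistable of phase $\psi+\theta_s(M)$ for all nonzero $V\in\PP(\psi)$ and all indecomposable $M\in\TT_1$.
\end{dfn}

\begin{prop}\label{prop_product}
For each $s\in[0,1]$ there is a unique $s$-adapted stability condition $\tau_s$. It has the support property, and every $E\in\DD$ satisfies
\begin{equation}\label{eq_mass}
\sum_{j=1}^{D-1}w_j\,m_\sigma(E_j)\le m_{\tau_1}(E).
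\end{equation}
\end{prop}

The proof needs two lemmas.

\begin{lemma}\label{lem_window}
Let $\tau$ be $s$-adapted and let $E$ be $\tau$-semistable of phase $\phi$.
\begin{enumerate}
\item Each $E_j$ lies in $\PP([\phi-\frac12+\eta,\phi+\frac12-\eta])$.
\item If $s>0$, then $\re\big(ie^{-i\pi\phi}Z^{\mathrm{im}}(E)\big)\ge0$.
\item We have $\|[E]\|\le C|Z_s(E)|$, with $C$ independent of $s$, $\tau$ and $E$.
\end{enumerate}
Moreover, $\tau$ is the only $s$-adapted stability condition.
\end{lemma}

\begin{proof}
By \eqref{eq_adj}, for every indecomposable $M$ we have
\[
E_M\in\PP\big([\phi-\theta_s(\Se M),\ \phi-\theta_s(M)]\big).
\]
Since $P_j$ and $\Se P_j$ belong to $\HH$, this gives (1).

Let $P_j'$ be the indecomposable projectives of the heart of $\TT_1$ with phases in $(0,1]$, and $L_j'$ the corresponding simple objects. Then $Z^{\mathrm{im}}(E)=\sum_j\im z(L'_j)\,Z(E_{P_j'})$, with nonnegative coefficients. For $s>0$ we have $E_{P_j'}\in\PP([\phi-1,\phi))$. So $e^{-i\pi\phi}Z^{\mathrm{im}}(E)$ lies in the closed lower half plane, which is (2).

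From (1), (2) and Lemma \ref{lem_weights} we get
\[
|Z_s(E)|\ge\re\big(e^{-i\pi\phi}Z_0(E)\big)=\sum_jw_j\re\big(e^{-i\pi\phi}Z(E_j)\big)\ge\sin(\pi\eta)\sum_jw_j\,m_\sigma(E_j).
\]
As $[E]=\sum_j[E_j]\otimes[L_j]$ and $\sigma$ has the support property, (3) follows.

Finally, let $\tau'$ be $s$-adapted too. By (1), the $\tau'$-phases of the objects $E_j\boxtimes L_j$, and hence those of $E$, differ from $\phi$ by at most $1-2\eta$. Thus $\mathrm{dist}(\tau,\tau')<1$, and Theorem \ref{thm_bridgeland}(1) applies.
\end{proof}

\begin{lemma}\label{lem_open}
There are $C_1,\epsilon_0>0$ with the following property. If $\tau$ is $s$-adapted and $s<s'\le\min(1,s+\epsilon_0)$, then there is an $s'$-adapted $\tau'$ with $\mathrm{dist}(\tau,\tau')<C_1(s'-s)$.
\end{lemma}

\begin{proof}
Write $\epsilon=C_1(s'-s)$. By Lemma \ref{lem_window}(3) and Theorem \ref{thm_bridgeland}(2), we can choose $C_1$ and then $\epsilon_0$, independently of $s$, so that $\epsilon<\eta/4$, $|\theta_{s'}-\theta_s|\le\epsilon$, and there is a stability condition $\tau'$ with central charge $Z_{s'}$ and $\mathrm{dist}(\tau,\tau')<\epsilon$. We check that $\tau'$ is $s'$-adapted.

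Take $0\ne V\in\PP(\psi)$ and an indecomposable $M\in\HH$, and put $\phi=\psi+\theta_{s'}(M)$. Let
\[
E\to V\boxtimes M\to E'
\]
be the triangle in which $E$ is the first HN factor with respect to $\tau'$. All the $\tau'$-phases of $V\boxtimes M$ are within $2\epsilon$ of $\phi$, and $Z_{s'}(V\boxtimes M)\in\mathbb R_{>0}e^{i\pi\phi}$. So it is enough to show that
\begin{equation}\label{eq_goal}
\im\big(e^{-i\pi\phi}Z_{s'}(E)\big)\le0.
\end{equation}

The $\tau$-phases of $E$ and $E'$ are within $3\epsilon<\eta$ of $\phi$. By Lemma \ref{lem_window}(1), all the $E_j$ and $E_j'$ lie in the heart $\mathcal A=\PP((\phi-\frac12,\phi+\frac12])$, which also contains $V$. The representation $M$ has one-dimensional spaces along an interval, joined by isomorphisms. Therefore $E_j=0$ outside this interval. Inside it, the $E_j$ are subobjects of $V$ in $\mathcal A$ which increase along the arrows. So do the numbers
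\[
\rho_j=\frac{\re(e^{-i\pi\phi}Z(E_j))}{\re(e^{-i\pi\phi}Z(V))}\ge0 .
\]
Each set $\{j:\rho_j>\lambda\}$, for $\lambda\geq0$, is then the support of a subrepresentation of $M$. Hence $\sum_j\rho_j[L_j]$ is a nonnegative combination of classes of subrepresentations of $M$. Since $M$ is semistable,
\[
\im\Big(e^{-i\pi\phi}Z(V)\sum_j\rho_j\,z_{s'}(L_j)\Big)\le0.
\]
Since $V$ is semistable, $e^{-i\pi\phi}Z(E_j)=\rho_je^{-i\pi\phi}Z(V)-iy_j$ with $y_j\ge0$. Substituting this in $Z_{s'}(E)=\sum_jZ(E_j)z_{s'}(L_j)$, we find that the left hand side of \eqref{eq_goal} is at most $-\sum_jy_jw_j\le0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_product}]
A t-structure on $\CC$ induces a t-structure on $\DD$, whose truncations are computed vertex by vertex. Apply this to the t-structures $\PP((\phi,\infty))$. We obtain a slicing of $\DD$ in which $E$ has phase $\phi$ if and only if $E_j\in\PP(\phi)$ for all $j$. Together with $Z_0$, it defines a $0$-adapted stability condition $\tau_0$, and $m_{\tau_0}(E)=\sum_jw_jm_\sigma(E_j)$. Lemmas \ref{lem_window} and \ref{lem_open} now give the existence, the uniqueness and the support property of $\tau_s$ for all $s$.

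For $N\gg0$, let $s'=s+1/N$ and let $E$ be $\tau_{s'}$-semistable of phase $\phi$. Its $\tau_s$-phases are within $C_1/N$ of $\phi$. Using Lemma \ref{lem_window}(2) for $\tau_{s'}$, we get
\[
\cos(\pi C_1/N)\,m_{\tau_s}(E)\le\re\big(e^{-i\pi\phi}Z_s(E)\big)\le\re\big(e^{-i\pi\phi}Z_{s'}(E)\big)=m_{\tau_{s'}}(E).
\]
By \eqref{eq_triangle}, the inequality between the outer terms holds for every object $E$. Thus $\cos(\pi C_1/N)^Nm_{\tau_0}\le m_{\tau_1}$, and we obtain \eqref{eq_mass} as $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm_tensor}}\label{sec_proof}

From now on $D\ge3$ is invertible in $k$. Let $\TT$ be the homotopy category of graded factorizations of
\[
F=x_1^D+\dots+x_n^D.
\]
For $\bj\in\{1,\dots,D-1\}^n$ we set
\[
A_\bj=M_{0,j_1}\boxtimes\dots\boxtimes M_{0,j_n},\qquad w_\bj=w_{j_1}\cdots w_{j_n}.
\]
We write $A$ for the object $A_\bj$ with all $j_i=\lfloor D/2\rfloor$. Theorem \ref{thm_tensor} follows from the next two statements.

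\begin{thm}\label{thm_fermat}
There is a stability condition on $\TT$, with mass $m$, such that:
\begin{enumerate}
\item the grading shift $(1)$ preserves semistability and mass, and raises phases by $2/D$;
\item $m(A_{(1,\dots,1)})=1$;
\item $\sum_\bj w_\bj\,h(A_\bj^\vee\otimes Q)\le D^n\,m(Q)$ for every $Q\in\TT$.
\end{enumerate}
\end{thm}

Fix an integer $e>0$ and a variable $\beta$ of degree $-e$. By a \emph{family} we mean a graded factorization $\YY$ of $F$ over $S[\beta]$. Its fibre $\YY|_0=\YY/\beta$ is an object of $\TT$. Its fibre $\YY|_1=\YY/(\beta-1)$ is an ungraded factorization of $F$.

\begin{prop}\label{prop_degeneration}
Let $G$ be a graded factorization of $0$ of degree $D+e$ with $h(G)<\infty$. There is a family $\YY$ such that $\YY|_1$ is homotopy equivalent to $G\otimes A$ and
\[
m(\YY|_0)\le2^nh(G).
\]
\end{prop}

We prove Theorem \ref{thm_fermat} in Section \ref{sec_fermat} and Proposition \ref{prop_degeneration} in Section \ref{sec_langton}. They are combined, by semicontinuity, in Section \ref{sec_end}.

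\subsection{Stability conditions for the Fermat polynomial}\label{sec_fermat}

We first use a finer grading. Let $\Gamma_l$ be the abelian group with generators $e_1,\dots,e_l$ and relations $De_1=\dots=De_l$. Let $\TT_l$ be the homotopy category of $\Gamma_l$-graded factorizations of $x_1^D+\dots+x_l^D$, where $\deg x_i=e_i$. The external products $P_{j_1}\boxtimes\dots\boxtimes P_{j_l}$ generate $\TT_l$, and the morphisms between them are given by the K\"unneth formula. This yields an equivalence $\TT_l\simeq\Db(\Lambda^{\otimes l})$ compatible with external products, see \cite{FU, HIMO}.

Start with the stability condition $\sigma_0$ on $\Db(k)$ for which $k$ has phase $0$ and mass $1$. Let $\sigma_l$ be the $1$-adapted stability condition on $\TT_l$ obtained from $\sigma_{l-1}$ by Proposition \ref{prop_product}.

\begin{lemma}\label{lem_multi}
Each shift $(e_i)$ preserves $\sigma_l$-semistability and mass, and raises phases by $2/D$. Moreover, every $E\in\TT_l$ satisfies
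\[
\sum_{\bj\in\{1,\dots,D-1\}^l}w_\bj\,h(A_\bj^\vee\otimes E)\le D^l\,m_{\sigma_l}(E).
\]
\end{lemma}

\begin{proof}
We use induction on $l$. The functor $(e_i)$ sends $V\boxtimes M$ to $V(e_i)\boxtimes M$ if $i<l$, and to $V\boxtimes M(1)$ if $i=l$. So the stability condition obtained by transporting $\sigma_l$ along $(e_i)$ and rotating by $2/D$ is again $1$-adapted. By uniqueness it equals $\sigma_l$, which is the first claim.

The shift $(De_1)$ is $[2]$, and $P_j$ is a grading shift of $M_{0,j}$. Therefore
\begin{equation}\label{eq_total}
h(A_\bj^\vee\otimes E)=\sum_{a\in\{0,\dots,D-1\}^l}\dim\Hom^*\Big(P_{j_1}\boxtimes\dots\boxtimes P_{j_l},\,E\big(\textstyle\sum_i a_ie_i\big)\Big).
\end{equation}
Write $\bj=(\bj',j)$. By \eqref{eq_adj}, this number equals $\sum_{a=0}^{D-1}h\big(A_{\bj'}^\vee\otimes E(ae_l)_j\big)$. The inductive hypothesis and \eqref{eq_mass} give
\[
\sum_\bj w_\bj\,h(A_\bj^\vee\otimes E)\le D^{l-1}\sum_{a=0}^{D-1}\sum_jw_j\,m_{\sigma_{l-1}}\big(E(ae_l)_j\big)\le D^{l-1}\sum_{a=0}^{D-1}m_{\sigma_l}\big(E(ae_l)\big).
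\]
The right hand side is $D^l\,m_{\sigma_l}(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fermat}]
We induce $\sigma_n=(Z_n,\PP_n)$ to $\TT$ by the method of \cite{Pol, MMS}. Let $\lambda\mapsto|\lambda|$ be the homomorphism $\Gamma_n\to\Z$ with $|e_i|=1$. Its kernel $K$ has order $D^{n-1}$, which is invertible in $k$. The functor $u^*\colon\TT_n\to\TT$ which coarsens the grading has the exact right adjoint $u_*$ given by $(u_*Q)_\lambda=Q_{|\lambda|}$. We have $u_*u^*E=\bigoplus_{\nu\in K}E(\nu)$. Averaging over $K$ shows that $Q$ is naturally a direct summand of $u^*u_*Q$. Define
\[
\PP(\phi)=\{Q\in\TT:\ u_*Q\in\PP_n(\phi)\},\qquad Z(Q)=Z_n(u_*Q)/|K|.
\]
As $u_*$ is faithful, there are no nonzero morphisms which lower the phase. By Lemma \ref{lem_multi}, the group $K$ fixes $\sigma_n$, so $u^*\PP_n(\phi)\subset\PP(\phi)$. Hence $u^*u_*Q$ has an HN filtration. The idempotent which defines $Q$ acts on the terms of this filtration, and idempotents split in $\TT$, so $Q$ has an HN filtration too.

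Thus $(Z,\PP)$ is a stability condition, with $m(Q)=m_{\sigma_n}(u_*Q)/|K|$ and $m(u^*E)=m_{\sigma_n}(E)$. Property (1) follows from $u_*(Q(1))=(u_*Q)(e_1)$, and (2) from $|z(M_{0,1})|=1$. By \eqref{eq_total} and adjunction, $h(A_\bj^\vee\otimes u_*Q)=|K|\,h(A_\bj^\vee\otimes Q)$. So (3) follows from Lemma \ref{lem_multi}.
\end{proof}

\subsection{Degenerations of small mass}\label{sec_langton}

If $\YY$ is a family, then $\YY/\beta^N$ is free of finite rank over $S$, and we regard it as an object of $\TT$. The next lemma uses the elementary modifications of Langton \cite{Lan}; see \cite{AP} for their use in derived categories. It is here that the negativity of the degree of $\beta$ matters.

\begin{lemma}\label{lem_langton}
For every family $\YY$ there is a family $\YY'$ such that $\YY'|_1$ is homotopy equivalent to $\YY|_1$ and
\[
m(\YY'|_0)=\lim_{N\to\infty}\frac1N\,m(\YY/\beta^N).
\]
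\end{lemma}

\begin{proof}
Put $Q=\YY|_0$ and $\epsilon=2e/D$, and fix $\phi$ such that all the phases of $Q$ are at most $\phi$. Recall that the shift $(e)$ raises phases by $\epsilon$.

\textbf{Step 1:} The lemma holds with $\YY'=\YY$ if $Q\in\PP((\phi-\epsilon,\phi])$.

The object $\YY/\beta^N$ is filtered by the subobjects $\beta^l\YY/\beta^N\YY$, with quotients $Q(le)$ for $0\le l<N$. The phases of $Q(le)$ lie in $(\phi+(l-1)\epsilon,\phi+l\epsilon]$. These intervals are disjoint, and the deeper terms of the filtration have the higher phases. So the HN filtration of $\YY/\beta^N$ refines this filtration, and $m(\YY/\beta^N)=N\,m(Q)$.

\textbf{Step 2:} We reduce to Step 1.

Let $Q^+\to Q\to Q^-$ be the triangle in which $Q^+$ has phases $>\phi-\epsilon$ and $Q^-$ has phases $\le\phi-\epsilon$. Let $\mathcal R$ be the cone of $\beta\colon Q^-(e)\otimes k[\beta]\to Q^-\otimes k[\beta]$. Since $\YY$ is free over $S[\beta]$, we have $\Hom(\YY,\mathcal R)=\Hom_\TT(Q,Q^-)$. We use the map $Q\to Q^-$ to define a triangle of families
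\[
\YY_1\to\YY\to\mathcal R.
\]
The fibre $\mathcal R|_1$ is contractible, so $\YY_1|_1\simeq\YY|_1$. We also have $\mathcal R/\beta^N\simeq Q^-\oplus Q^-(Ne)[1]$. By \eqref{eq_triangle}, the masses of $\YY_1/\beta^N$ and $\YY/\beta^N$ differ by at most $2m(Q^-)$ for all $N$. So we may replace $\YY$ by $\YY_1$.

For $N=1$, the octahedral axiom gives a triangle
\[
Q^-(e)\to\YY_1|_0\to Q^+.
\]
Hence the phases of $\YY_1|_0$ are still at most $\phi$. The lowest one either exceeds $\phi-\epsilon$, or has increased by at least $\epsilon$. After finitely many such modifications, Step 1 applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_degeneration}]
A bounded complex $C$ of graded free $S$-modules folds into a graded factorization of $0$ of degree $D$, with even part $\bigoplus_lC_{2l}(lD)$ and odd part $\bigoplus_lC_{2l+1}(lD)$. Tensoring this with $A$ defines an exact functor
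\[
U\colon\Db(\mathrm{gr}\,S)\to\TT
\]
which commutes with the grading shift.

The object $U(k)$ is the external product of $n$ copies of the cone of $x\colon M_{0,t}(-1)\to M_{0,t}$, where $t=\lfloor D/2\rfloor$. Multiplication by $x$ on $k[x]/(x^t)$ has one-dimensional kernel and cokernel, so this cone is an extension of $M_{0,1}$ and $M_{t,t+1}[1]$. Therefore $U(k)$ is an iterated extension of $2^n$ objects of the form $A_{(1,\dots,1)}(a)[b]$, and $m(U(k))\le2^n$. It follows that $m(U(H))\le2^n\dim_kH$ for every graded module $H$ of finite length.

Let $G_\beta$ be $G\otimes k[\beta]$ with the maps $\delta_1$ and $\beta\delta_0$. It is a graded factorization of $0$ of degree $D$ over $S[\beta]$. So $\YY=G_\beta\otimes A$ is a family with $\YY|_1=G\otimes A$. The quotient $G_\beta/\beta^N$ is the folding of a bounded complex
\[
G_1\xrightarrow{\delta_1}G_0\xrightarrow{\delta_0}G_1\to\dots\to G_1\xrightarrow{\delta_1}G_0
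\]
with $2N$ terms, where we omit the grading shifts. Its homology consists of $\ker\delta_1$, of $\coker\delta_1$, and of $N-1$ copies of each of $H_0(G)$ and $H_1(G)$. Thus
\[
m(\YY/\beta^N)\le(N-1)\,2^nh(G)+m\big(U(\ker\delta_1)\big)+m\big(U(\coker\delta_1)\big),
\]
and we conclude by Lemma \ref{lem_langton}.
\end{proof}

\subsection{End of the proof}\label{sec_end}

\begin{proof}[Proof of Theorem \ref{thm_tensor}]
Let $d$ be the degree of $X$ and $G$, and put $Y=X\otimes G$. Suppose first that we are given $D$, invertible in $k$, with $3\le D<d$. Put $e=d-D$, take $\YY$ as in Proposition \ref{prop_degeneration}, and let $Q=\YY|_0$. Define $X_\beta$ in the same way as $G_\beta$.

For each $\bj$, consider the graded factorization $X_\beta\otimes\YY\otimes A_\bj^\vee$ of $0$ over $S[\beta]$. Every $x_i^D$ is null-homotopic on $A_\bj$. So the homology of this complex is a finitely generated graded $k[\beta]$-module, and its torsion is supported at $\beta=0$. The total homology of the fibre at $1$ is therefore no larger than that of the fibre at $0$. At $\beta=0$, one of the two maps of $X_\beta$ vanishes, so this fibre is filtered by $\rk X$ copies of $Q\otimes A_\bj^\vee$, up to shift. Hence
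\begin{equation}\label{eq_semi}
h(Y\otimes A\otimes A_\bj^\vee)\le\rk(X)\,h(A_\bj^\vee\otimes Q).
\end{equation}

Write $\bar\jmath=\min(j,D-j)$. In one variable, both homology modules of $M_{0,j}^\vee\otimes M_{0,\lfloor D/2\rfloor}$ are isomorphic to $k[x]/(x^{\bar\jmath})$. As $k[x]$ is a principal ideal domain, this complex is homotopy equivalent to the sum of the Koszul complex on $x^{\bar\jmath}$ and its shift. By Lemma \ref{lem_koszul}, the left hand side of \eqref{eq_semi} is thus
\[
2^n\,h\big(Y/(x_1^{\bar\jmath_1},\dots,x_n^{\bar\jmath_n})Y\big)\ge2^n\,\frac{\bar\jmath_1\cdots\bar\jmath_n}{(4d)^n}\,h(Y).
\]
We multiply \eqref{eq_semi} by $w_\bj$ and sum over $\bj$. Theorem \ref{thm_fermat}(3) and the bound $m(Q)\le2^nh(G)$ give
\begin{equation}\label{eq_almost}
h(X\otimes G)\le\Big(\frac{4dD}{\gamma_D}\Big)^n\rk(X)\,h(G),\qquad\text{where }\gamma_D=\sum_{j=1}^{D-1}w_j\,\bar\jmath.
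\end{equation}

To finish, we substitute $x_i\mapsto x_i^N$. The resulting factorizations have degree $Nd$, and $G$ remains of Jacobian type. Both $h(G)$ and $h(X\otimes G)$ are multiplied by $N^n$. One of the integers $Nd-1$ and $Nd-2$ is invertible in $k$. For $N\gg0$ we take it as $D$, and we obtain \eqref{eq_almost} with $Nd$ in place of $d$. Since
\[
\lim_{D\to\infty}\frac{\gamma_D}{D^2}=\int_0^{1/2}y\sin(\pi y)\,dy=\frac1{\pi^2},
\]
the theorem follows as $N\to\infty$.
\end{proof}

\section{Lower bounds for matrix factorizations}\label{sec_bounds}

We now compare Theorem \ref{thm_tensor} with lower bounds for the homology of tensor powers. In the next lemma, $W$ and $c$ are as in the introduction, and $S$ may have any positive weights.

\begin{lemma}\label{lem_reduction}
Let $E$ be a reduced graded matrix factorization of $W$ of size $r$. There is a graded factorization $G$ of $0$ over a standard graded polynomial ring in $c$ variables such that $0<h(G)<\infty$ and
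\[
h(G^{\otimes q})\le(4\pi^2)^c\,(2r)^{2(q-1)}\,h(G)\qquad\text{for all }q\ge1.
\]
If $c=n$ and $E$ is rigid, then we can take $G$ with $H_1(G)=0$.
\end{lemma}

\begin{proof}
Let $d$ be the degree of $W$. Differentiating $\delta^2=W$ shows that each $\partial_iW$ is null-homotopic on $E$, and so is $W=\delta\delta_0+\delta_0\delta$. Substitute $x_i\mapsto x_i^{a_i}$, where $a_i$ is the weight of $x_i$, and then restrict to a general linear subspace of dimension $c$. We get a reduced graded factorization $E'$ of degree $d$ over a standard graded polynomial ring in $c$ variables. The images of $W$ and of the $\partial_iW$ are null-homotopic on $E'$, have degree at most $d$, and generate an $\mm$-primary ideal. This ideal contains a regular sequence of $c$ forms of degree $d$.

So $G=E'^\vee\otimes E'$ is of Jacobian type, and its rank is $(2r)^2$. As $E'$ is reduced, its identity is not null-homotopic, and $h(G)>0$. The inequality is Theorem \ref{thm_tensor} for $X=G^{\otimes(q-1)}$.

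If $c=n$, then $G$ is a flat base change of $E^\vee\otimes E$, whose odd homology is $\Ext^1_{S/(W)}(M,M)$ for $M=\coker\delta_1$.
\end{proof}

\subsection{Positive characteristic}

The following inequality is proved in \cite{Van} for $p=2$ and complexes with a flag. It reflects the exactness of the Tate construction on $p$-th tensor powers, see \cite[Section III.1]{NS}. We adapt the argument to our setting.

\begin{prop}\label{prop_tate}
Assume that $k$ has characteristic $p>0$. If $G$ is a graded factorization of $0$ over $S$ with $h(G)<\infty$, then $h(G^{\otimes p})\ge p^nh(G)$.
\end{prop}

\begin{proof}
Let $g$ generate the cyclic group $C_p$. Let $\Pi$ be the acyclic $\Z/2$-graded complex with both terms equal to $k[C_p]$, and with maps $1-g$ and $(1-g)^{p-1}$. Let $C$ be a $\Z/2$-graded complex of finitely generated $S$-modules with an action of $C_p$. We equip $(C\otimes_{k[C_p]}\Pi)\otimes_SS[[t]]$ with the differential $\delta_C+t\delta_\Pi$, we denote its total homology by $\widehat H(C)$, and we put $T(C)=\widehat H(C)[t^{-1}]$.

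The functor $T$ turns short exact sequences into long exact sequences. It vanishes on induced complexes $C'\otimes k[C_p]$, because $\Pi$ is contractible over $k$. The module $\widehat H(C)$ is finitely generated over $S[[t]]$, hence $t$-adically complete, and $\widehat H(C)/t$ embeds in $H(C)^{\oplus2}$. Therefore
\begin{equation}\label{eq_smith}
\dim_{k((t))}T(C)\le2h(C).
\end{equation}

For a $\Z/2$-graded complex $P$ of finitely generated projective $S$-modules, put $\Psi(P)=T(P^{\otimes p})$, where $C_p$ permutes the factors cyclically. Let $0\to P'\to P\to P''\to0$ be an exact sequence of such complexes. Filter $P^{\otimes p}$ by the number of factors lying in $P'$. The extreme quotients are $P'^{\otimes p}$ and $P''^{\otimes p}$, and the others are induced. It follows that $\Psi$ is additive and that $\Psi(P')\to\Psi(P)\to\Psi(P'')$ is exact. By \eqref{eq_smith}, $\Psi$ kills contractible complexes. So $\Psi$ is a homological functor on the homotopy category.

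A homology class of $P$ of parity $i$ is a morphism $S[i]\to P$, and $\Psi(af)=a^p\Psi(f)$ for $a\in S$. Writing $\mathrm{Fr}^*$ for the pullback along Frobenius, we get a natural map
\[
\bigoplus_{i=0,1}\mathrm{Fr}^*H_i(P)\otimes_S\Psi(S[i])\longrightarrow\Psi(P).
\]
Each $\Psi(S[i])$ is free of rank $2$ over $S[[t]][t^{-1}]$, and Frobenius is flat. So the source is a homological functor too. The map is an isomorphism when $P$ has zero differential, and hence on the triangulated subcategory generated by such complexes.

This subcategory contains every $P$. Indeed, choose a complex with zero differential and a map from it to $P$ which is surjective on homology. The homology of the cone is a syzygy module of $H(P)$. Since $S$ has finite global dimension, finitely many such steps lead to an acyclic complex. The cycles of an acyclic complex are syzygies of arbitrarily high order, so they are projective and the complex is contractible.

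Frobenius pullback multiplies lengths by $p^n$. Thus $\dim_{k((t))}\Psi(G)=2p^nh(G)$, and \eqref{eq_smith} gives the result.
\end{proof}

\begin{thm}\label{thm_charp}
Assume that $k$ has characteristic $p>0$, and let $q>1$ be a power of $p$. The size $r$ of a reduced graded matrix factorization of a weighted homogeneous polynomial $W$ satisfies
\[
2r\ge\Big(\frac{q}{4\pi^2}\Big)^{c/(2q-2)}.
\]
In particular, Theorem \ref{thm_main} holds.
\end{thm}

\begin{proof}
Take $G$ as in Lemma \ref{lem_reduction}. Applying Proposition \ref{prop_tate} repeatedly, we obtain
\[
q^c\,h(G)\le h(G^{\otimes q})\le(4\pi^2)^c\,(2r)^{2(q-1)}\,h(G),
\]
and we can divide by $h(G)$.

For Theorem \ref{thm_main}, let $q$ be the least power of $p$ with $q\ge79$. Then $q>8\pi^2$ and $2q-2<158p$. For $p=2$ this gives $q=128$, and $\log_2(128/4\pi^2)>254/150$.
\end{proof}

\begin{cor}
Let $V\subset\mathbb P^{n-1}$ be a smooth hypersurface of degree $d$ in characteristic $p>0$, with $n\ge3$. An ACM bundle on $V$ which is not a direct sum of line bundles $\mathcal O_V(j)$ has rank at least $2^{n/(158p)}/(2d)$.
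\end{cor}

\begin{proof}
After removing the summands $\mathcal O_V(j)$, the bundle is the cokernel of the map $\delta_1$ of a reduced graded matrix factorization of the equation $W$ of $V$ \cite{Eis}. If the bundle has rank $\rho$, then $\det\delta_1$ is a nonzero scalar multiple of $W^\rho$. The entries of $\delta_1$ lie in $\mm$, so the size is at most $d\rho$.
\end{proof}

For instance, for fixed $p$ the ranks of such bundles on Calabi--Yau hypersurfaces grow exponentially with the dimension.

\begin{example}\label{ex}
The constant $4\pi^2$ in Theorem \ref{thm_tensor} cannot be replaced by one smaller than $\sqrt2$. We use a matrix which appears in the work of Brown and Erman \cite{BE}. Let $p=2$ and $S=k[x_1,y_1,\dots,x_l,y_l]$, so that $n=2l$. Let $\delta$ be the endomorphism of $(S^2)^{\otimes l}$ given by the sum of the matrices
\[
\begin{pmatrix}x_iy_i&x_i^2\\ y_i^2&x_iy_i\end{pmatrix},
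\]
the $i$-th one acting on the $i$-th factor. Then $\delta^2=0$, the homology of $\delta$ is $k$, and the $x_i^2$ and $y_i^2$ are null-homotopic. So $G=(\delta,\delta)$ is of Jacobian type and degree $4$, with $\rk G=2^{l+1}$ and $h(G)=2$. By Proposition \ref{prop_tate},
\[
h(G\otimes G)\ge2^nh(G)=2^{n/2-1}\rk(G)\,h(G).
\]
\end{example}

\subsection{Rigid factorizations}\label{sec_rigid}

In arbitrary characteristic, Proposition \ref{prop_tate} is replaced by a computation with the cyclic Adams operations of Brown, Miller, Thompson and Walker \cite{BMTW}. We recall the argument.

\begin{lemma}\label{lem_adams}
Let $\ell$ be a prime which is invertible in $k$, and let $G$ be a graded factorization of $0$ over $S$ with $h(G)<\infty$. Then $h(G^{\otimes\ell})\ge\ell^n|\chi(G)|$.
\end{lemma}

\begin{proof}
Identify the $\ell$-th roots of unity in $k$ with the complex ones. Put $\lambda(G)=\sum_\zeta\zeta\,\chi\big((G^{\otimes\ell})_\zeta\big)$, where $(G^{\otimes\ell})_\zeta$ is the $\zeta$-eigenspace of the cyclic permutation. It suffices to show that $\lambda(G)=\ell^n\chi(G)$.

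The number $\lambda$ is additive on exact sequences, since the induced complexes in the filtration used for Proposition \ref{prop_tate} contribute $0$. It vanishes on contractible complexes, so it is a homotopy invariant. By the construction at the end of that proof (see also \cite[Theorem 3.2]{BE}), $G$ is homotopy equivalent to a complex $(P,\partial+\partial')$. Here $(P,\partial)$ is a finite free resolution of $H(G)$, and $\partial'$ lowers the resolution degree by at least $2$. The equivariant spectral sequence of the filtration of $P^{\otimes\ell}$ by resolution degree gives $\lambda(G)=\lambda(P,\partial)$.

By additivity, we are reduced to the Koszul resolution of $k$. The homology of its $\ell$-th tensor power is the exterior algebra on $n$ copies of the reduced regular representation, placed in odd degree. Hence $\lambda=\prod_{\zeta\ne1}(1-\zeta)^n=\ell^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rigid}]
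Take $G$ as in Lemma \ref{lem_reduction}, with $H_1(G)=0$, so that $\chi(G)=h(G)$. Choose $\ell\in\{101,103\}$ invertible in $k$. Lemmas \ref{lem_reduction} and \ref{lem_adams} give
\[
2r\ge\Big(\frac{\ell}{4\pi^2}\Big)^{n/(2\ell-2)}.
\]
For both values of $\ell$, the right hand side is at least $2^{n/150}$.
\end{proof}

\begin{thebibliography}{BMTW17}

\bibitem[AP06]{AP} D.~Abramovich and A.~Polishchuk. Sheaves of t-structures and valuative criteria for stable complexes. \emph{J. Reine Angew. Math.}, 590:89--130, 2006.

\bibitem[ALT26]{ALT} A.~Aravena, P.~Liu, and J.~Tevelev. Gepner stability conditions on hypersurface categories. arXiv:2611.05350, 2026.

\bibitem[ABI07]{ABI} L.~L. Avramov, R.-O. Buchweitz, and S.~Iyengar. Class and rank of differential modules. \emph{Invent. Math.}, 169:1--35, 2007.

\bibitem[BM11]{BM} A.~Bayer and E.~Macr\`i. The space of stability conditions on the local projective plane. \emph{Duke Math. J.}, 160:263--322, 2011.

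\bibitem[Bri07]{Bri07} T.~Bridgeland. Stability conditions on triangulated categories. \emph{Ann. of Math.}, 166:317--345, 2007.

\bibitem[BE22]{BE} M.~K. Brown and D.~Erman. Minimal free resolutions of differential modules. \emph{Trans. Amer. Math. Soc.}, 375, 2022.

\bibitem[BMTW17]{BMTW} M.~K. Brown, C.~Miller, P.~Thompson, and M.~E. Walker. Adams operations on matrix factorizations. \emph{Algebra Number Theory}, 11:2165--2192, 2017.

\bibitem[BW24]{BW} M.~K. Brown and M.~E. Walker. Ranks of matrix factorizations and sheaf cohomology. arXiv:2412.01060, 2024.

\bibitem[Bru81]{Bru} W.~Bruns. The Eisenbud--Evans generalized principal ideal theorem and determinantal ideals. \emph{Proc. Amer. Math. Soc.}, 83:19--24, 1981.

\bibitem[BGS87]{BGS} R.-O. Buchweitz, G.-M. Greuel, and F.-O. Schreyer. Cohen--Macaulay modules on hypersurface singularities II. \emph{Invent. Math.}, 88:165--182, 1987.

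\bibitem[Eis80]{Eis} D.~Eisenbud. Homological algebra on a complete intersection, with an application to group representations. \emph{Trans. Amer. Math. Soc.}, 260:35--64, 1980.

\bibitem[Erm21]{Erm} D.~Erman. Matrix factorizations of generic polynomials. arXiv:2112.08864, 2021.

\bibitem[FU11]{FU} M.~Futaki and K.~Ueda. Homological mirror symmetry for Brieskorn--Pham singularities. \emph{Selecta Math. (N.S.)}, 17:435--452, 2011.

\bibitem[HLR25]{HLR} D.~Halpern-Leistner and A.-A. Robotis. The space of augmented stability conditions. Preprint, 2025.

\bibitem[HIMO23]{HIMO} M.~Herschend, O.~Iyama, H.~Minamoto, and S.~Oppermann. Representation theory of Geigle--Lenzing complete intersections. \emph{Mem. Amer. Math. Soc.}, 285, 2023.

\bibitem[Ike21]{Ike} A.~Ikeda. Mass growth of objects and categorical entropy. \emph{Nagoya Math. J.}, 244:136--157, 2021.

\bibitem[KST07]{KST} H.~Kajiura, K.~Saito, and A.~Takahashi. Matrix factorizations and representations of quivers II: type ADE case. \emph{Adv. Math.}, 211:327--362, 2007.

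\bibitem[Lan75]{Lan} S.~G. Langton. Valuative criteria for families of vector bundles on algebraic varieties. \emph{Ann. of Math.}, 101:88--110, 1975.

\bibitem[LRT26]{LRT} A.~F. Lopez, D.~Raychaudhury, and Y.~Takahashi. A linear lower bound on the Ulrich complexity of hypersurfaces. arXiv:2607.03944, 2026.

\bibitem[MMS09]{MMS} E.~Macr\`i, S.~Mehrotra, and P.~Stellari. Inducing stability conditions. \emph{J. Algebraic Geom.}, 18:605--649, 2009.

\bibitem[NS18]{NS} T.~Nikolaus and P.~Scholze. On topological cyclic homology. \emph{Acta Math.}, 221:203--409, 2018.

\bibitem[Pol07]{Pol} A.~Polishchuk. Constant families of t-structures on derived categories of coherent sheaves. \emph{Mosc. Math. J.}, 7:109--134, 2007.

\bibitem[Tak05]{Tak} A.~Takahashi. Matrix factorizations and representations of quivers I. arXiv:math/0506347, 2005.

\bibitem[Tod14]{Tod} Y.~Toda. Gepner type stability conditions on graded matrix factorizations. \emph{Algebr. Geom.}, 1:613--665, 2014.

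\bibitem[Van26]{Van} K.~VandeBogert. Carlsson's conjecture and the generalized total rank conjecture in characteristic two. arXiv:2607.22844, 2026.

\bibitem[Wal17]{Wal} M.~E. Walker. Total Betti numbers of modules of finite projective dimension. \emph{Ann. of Math.}, 186:641--646, 2017.

\bibitem[Wu26]{Wu} D.~Wu. Construction of stability conditions on some Kuznetsov components. arXiv:2611.02388, 2026.

\end{thebibliography}

\end{document}
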